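\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\bn}{\mathbf n}
\newcommand{\T}{\intercal}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\vr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Stability of Nevo--Thangavelu maximal functions]
{The stability problem for Nevo--Thangavelu maximal functions on two-step nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

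\begin{abstract}
Let $G=\R^d\times\R^m$ be a two-step nilpotent Lie group with $d\ge3$. We consider the maximal operator generated by the automorphic dilates of a positively curved convex hypersurface in a tilted copy of $\R^d$. On every M\'etivier group and for every tilt, we show that this operator is bounded on $L^p(G)$ exactly when $p>\frac d{d-1}$. This proves a conjecture of M\"uller and Seeger that was known for Heisenberg groups and for small tilts. We also find all two-step groups on which this range survives small tilts: they are the groups whose commutator forms have corank at most one. Finally, we settle the high-rank case for $m\le2$. This proves a conjecture of Ryu and completes the determination of the $L^p$ range for these groups.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the effect of a linear tilt on the spherical maximal theorem for two-step nilpotent groups. Let $G$ be such a group, simply connected, and split its Lie algebra as $\mathfrak g_1\oplus\mathfrak g_2$, where $\mathfrak g_2$ is central and contains all commutators. In exponential coordinates $G=\R^d\times\R^m$ and
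\[
(x,u)\cdot(y,v)=(x+y,\ u+v+x^\T\vec Jy),\qquad x^\T\vec Jy=(x^\T J_iy)_{i=1}^m,
\]
with real skew-symmetric matrices $J_1,\dots,J_m$. The dilations $(x,u)\mapsto(tx,t^2u)$ are automorphisms. For $\theta\in\R^m$ put $J^\theta=\sum_i\theta_iJ_i$. One calls $G$ a \emph{M\'etivier group} if $J^\theta$ is invertible for all $\theta\ne0$. Groups of Heisenberg type are examples.

Fix a bounded open convex set $\Omega\subset\R^d$ with $0\in\Omega$, whose boundary $\Sigma$ is smooth and has positive curvature, and let $\mu$ be normalized surface measure on $\Sigma$. A linear map $\La:\R^d\to\R^m$, the \emph{tilt}, lifts $\Sigma$ to the surface $\{(\om,\La\om):\om\in\Sigma\}$ in $G$. Convolution with the dilates of this surface gives, for Schwartz functions $f$,
\[
A_tf(x,u)=\int_\Sigma f(x-t\om,\ u-t^2\La\om-t\,x^\T\vec J\om)\,d\mu(\om),
\qquad \fM f=\sup_{t>0}|A_tf|.
\]
We assume $d\ge3$ throughout.

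The case $\La=0$ goes back to Nevo and Thangavelu \cite{NeT}. The sharp range $p>\frac d{d-1}$ was found by M\"uller and Seeger \cite{MS} and by Narayanan and Thangavelu \cite{NaT} on Heisenberg groups, and in \cite{MS} also on M\'etivier groups. After partial results of Liu and Yan \cite{LY}, Ryu and Seeger \cite{RS1} obtained the same range on all two-step groups.

If $\La\ne0$, the dilations move the plane that carries the surface. On M\'etivier groups, M\"uller and Seeger \cite{MS} proved boundedness for $p>\frac{3d-1}{3d-4}$ and conjectured that $p>\frac d{d-1}$ suffices; see the account in \cite{ACPS}. Anderson, Cladek, Pramanik and Seeger \cite{ACPS} confirmed this on Heisenberg groups, using decoupling. Roos, Seeger and Srivastava \cite{RSS} treated spheres in M\'etivier groups under the smallness condition $|\La^\T\theta|<\|(J^\theta)^{-1}\|^{-1}$, and asked what happens without it.

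On other groups an arbitrarily small tilt can shrink the range. To describe this, put
\[
\la^\theta=\La^\T\theta,\qquad
S^\theta=\begin{pmatrix}J^\theta\\ (\la^\theta)^\T\end{pmatrix},\qquad
r=\min\{\rank S^\theta:\la^\theta\ne0\}.
\]
Part (i) of the next theorem is due to Ryu and Seeger, and part (ii) to Ryu.

\begin{thm}[\cite{RS2}, \cite{Ry}]\label{thm:known}
Let $\La\ne0$ and $r\le d-1$.
\begin{itemize}
\item[(i)] If $\fM$ is bounded on $L^p(G)$, then $p=\infty$ when $r=1$, and $p>\frac{r+1}r$ when $r\ge2$.
\item[(ii)] If $m\le2$ and $2\le r\le d-2$, then $\fM$ is bounded on $L^p(G)$ for $p>\frac{r+1}r$.
\end{itemize}
\end{thm}

The paper \cite{Ry} also treats $r\le d-2$ for larger $m$. In the high-rank case $r\ge d-1$, its method stops at $p>\frac{d-1}{d-2}$. For $m=1$ and $d\ge4$, Remark (b) in its introduction conjectures that the true range is then $p>\frac d{d-1}$.

\subsection*{Main results}
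We study the high-rank case, which contains all M\'etivier groups. Let $s_1(\theta)\ge\dots\ge s_d(\theta)$ be the singular values of $S^\theta$, and let $\cP_k(\theta)=s_1(\theta)\cdots s_k(\theta)$. We consider the condition
\begin{equation}\tag{$H_k$}
\cP_k(\theta)\ge c\,|\la^\theta|^k\quad\text{for some $c>0$ and all $\theta\in\R^m$.}
\end{equation}
For $k=r\le d-2$ this is the {\L}ojasiewicz inequality used in \cite{Ry}. On a M\'etivier group $s_d(\theta)\gc|\theta|$, so $(H_d)$ holds for every tilt. Our first theorem therefore proves the conjecture of M\"uller and Seeger.

\begin{thm}\label{thm:metivier}
If $(H_d)$ holds, then $\fM$ is bounded on $L^p(G)$ if and only if $\frac d{d-1}<p\le\infty$. In particular this is so for every tilt on every M\'etivier group.
\end{thm}

The M\'etivier condition is not necessary for stability. The next theorem identifies the stable groups.

\begin{thm}\label{thm:stable}
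The following are equivalent.
\begin{itemize}
\item[(i)] For all sufficiently small $\La$, the operator $\fM$ is bounded on $L^p(G)$ for every $p>\frac d{d-1}$.
\item[(ii)] $\rank J^\theta\ge d-1$ for all $\theta\ne0$.
\end{itemize}
If $d$ is even or $m\le2$, then \textup{(ii)} implies the conclusion of \textup{(i)} for all $\La$.
\end{thm}

For $m\le2$ we need no assumption beyond high rank. The case $m=1$ contains Ryu's conjecture.

\begin{thm}\label{thm:m2}
Let $m\le2$, $\La\ne0$ and $r\ge d-1$. Then $\fM$ is bounded on $L^p(G)$ if and only if $\frac d{d-1}<p\le\infty$.
\end{thm}

In the remaining situations we have a partial result, with the exponent that \cite{MS} obtained on M\'etivier groups.

\begin{thm}\label{thm:general}
If $d\ge4$ and $(H_{d-1})$ holds, then $\fM$ is bounded on $L^p(G)$ for $\frac{3d-1}{3d-4}<p\le\infty$.
\end{thm}

\subsection*{Remarks}\hfill

(a) Theorems \ref{thm:known} and \ref{thm:m2} give the complete answer for $m\le2$ and $\La\ne0$. If $r=1$, then $\fM$ is bounded only on $L^\infty$. Otherwise it is bounded on $L^p(G)$ exactly when
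\[
p>1+\frac1{\min(r,d-1)}.
\]

(b) The oscillatory part of the proof is an $L^2$ estimate, and no decoupling is used. Thus we also get a new proof of the maximal theorem of \cite{ACPS}, though not of the fixed-time Sobolev estimates in that paper.

(c) For $m\ge3$ our results are not a full classification. For example, let $m\ge3$, let $d\ge5$ be odd, and let every $J^\theta$, $\theta\neq0$, have rank $d-1$. For large tilts violating $(H_d)$ we do not decide the range $\frac d{d-1}<p\le\frac{3d-1}{3d-4}$. We also prove no endpoint estimates.

\subsection*{Outline of the paper}
Section \ref{sec:red} reduces the positive results to Proposition \ref{prop:key}, an $L^2$ space-time estimate for twisted convolutions which is uniform in the matrix $S^\theta$. Space-time estimates were used for this problem in \cite{NaT,RSS,RS1}. The surfaces $t\Sigma$ sweep out a cone in $\R^{d+1}$. For large tilts this cone can be nearly tangent to all directions on which $(S^\theta)^\T$ is small, and the space-time operator then degenerates. We measure the tangency by a function $h$.

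Section \ref{sec:osc} proves the proposition. Let $\sigma\sim R$ be the frequency dual to the defining function of the cone. Freezing $\sigma$, which corresponds to the freezing of a variable in \cite{Ry}, costs a factor $R$ in the squared norm. We recover this factor in two steps. First, two values of $\sigma$ interact only if they differ by at most about $h^{-2}$. Second, convexity confines the degenerate part of each fiber of the canonical relation to a short arc, which gains a factor $h$. The second step weakens near the rulings of the cone, but there the frequency in $t$ is small, and this compensates. We repeatedly pair a gradient with a vector on which the skew-symmetric part vanishes, a device taken from \cite{MS,RS1}.

Section \ref{sec:nec} contains the necessary conditions and some examples. Appendix \ref{app} passes from $1\le t\le2$ to all $t>0$.

\subsection*{Notation}
The symbols $\lc$, $\gc$, $\sim$ have their usual meaning. The letters $R,N$ denote powers of $2$ that are at least $1$. The number $\eps>0$ is arbitrarily small and may change from line to line, and constants may depend on it. We write $\|T\|_p$ for the norm of $T:L^p(G)\to L^p(G\times\R)$, and $\|T\|$ for an $L^2$ operator norm on Euclidean spaces. Fix an even $\beta\in C_c^\infty((-2,2))$ with $0\le\beta\le1$ and $\beta=1$ on $[-1,1]$. Put $\beta_1=\beta$, and $\beta_R(s)=\beta(s/R)-\beta(2s/R)$ for $R\ge2$.

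\section{Frequency decompositions and reduction to $L^2$ estimates}\label{sec:red}

\subsection{A single-scale formulation}
For the positive results we may assume $\La\ne0$, by \cite{RS1}. A skew-symmetric matrix has even rank, so for even $d$ condition (ii) of Theorem \ref{thm:stable} is the M\'etivier condition. For any $d$ it implies $r\ge d-1$. Hence it suffices to consider four cases:
\begin{itemize}
\item[(I)] $(H_d)$ holds.
\item[(II)] $d$ is odd, $\rank J^\theta=d-1$ for all $\theta\ne0$, and $\La$ is small in terms of $G$ and $\Omega$.
\item[(III)] $m\le2$ and $r\ge d-1$.
\item[(IV)] $d\ge4$ and $(H_{d-1})$ holds.
\end{itemize}
Put $p_0=\frac d{d-1}$ in cases (I)--(III), and $p_0=\frac{3d-1}{3d-4}$ in case (IV).

Condition $(H_{d-1})$ holds in every case. In (I) we have $\cP_{d-1}\ge\cP_d^{(d-1)/d}$. In (II) we have $s_{d-1}(\theta)\gc|\theta|$, since adding a row to $J^\theta$ does not decrease its singular values. In (III) we argue as in \cite{Ry}. The function $\cP_{d-1}^2$ is comparable to the sum of the squares of the minors of order $d-1$ of $S^\theta$. This is a homogeneous polynomial, positive on $\{|\la^\theta|=1\}$. That set is compact or a pair of lines, and a positive polynomial in one variable has a positive infimum.

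If $J^\theta=0$, then $\rank S^\theta\le1$, so $(H_{d-1})$ gives $\la^\theta=0$. The central variables in these directions are therefore only parameters. By a rotation of $\R^m$ and Fubini's theorem we may assume that $J_1,\dots,J_m$ are linearly independent. The nonzero singular values of $J^\theta$ come in pairs, so
\begin{equation}\label{s2}
s_1(\theta)\sim s_2(\theta)\sim|\theta|\gc|\la^\theta|.
\end{equation}

Let $\psi\in C_c^\infty((\frac12,4))$ equal $1$ on $[1,2]$, and put $\cA f(x,u,t)=\psi(t)A_tf(x,u)$. Let $P_N$ be the Fourier multiplier operator in the variable $t$ with symbol $\beta_N$.

\begin{thm}\label{thm:local}
In each of the four cases, for $p_0<p\le2$ there is $\eta>0$ such that $\|P_N\cA\|_p\lc N^{-1/p-\eta}$.
\end{thm}

Appendix \ref{app} deduces from this that $\fM$ is bounded on $L^p(G)$ for all $p>p_0$. The rest of this section proves Theorem \ref{thm:local}, assuming Proposition \ref{prop:key} below.

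\subsection{Dyadic decomposition}
Let $\vr$ be the Minkowski functional of $\Omega$, and put
\[
q=\tfrac12\vr^2,\qquad \phi(w,t)=q(w)-\tfrac12t^2,\qquad \bn(w)=(\nabla\vr(w),-1).
\]
Thus $\bn$ is normal to the cone $\{\vr(w)=t\}$. Let
\[
K=\{(w,t):\tfrac14\le\vr(w)\le8,\ \tfrac12\le t\le4\}.
\]
Polar coordinates show that there is a smooth function $a$, supported in $K$, with
\[
\cA f(x,u,t)=\int f(x-w,\ u-t\La w-x^\T\vec Jw)\,a(w,t)\,\boldsymbol\delta(\phi(w,t))\,dw,
\]
where $\boldsymbol\delta$ is the Dirac measure on $\R$. We have $\boldsymbol\delta=\sum_R\kappa_R$, where $\kappa_R(s)=\frac1{2\pi}\int e^{i\sigma s}\beta_R(\sigma)\,d\sigma$. For a function $\chi$ on $\R^d\setminus\{0\}$, homogeneous of degree $0$, define $\cA_R[\chi]$ by replacing $\boldsymbol\delta(\phi)$ with $\chi(w)\kappa_R(\phi)$. Write $\cA_R=\cA_R[1]$, so that $\cA=\sum_R\cA_R$. Minkowski's inequality gives
\begin{equation}\label{L1}
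\|\cA_R[\chi]\|_p\lc\|\chi\|_{L^1(\mu)},\qquad1\le p\le\infty.
\end{equation}
The Fourier transform in $u$ turns $\cA_R[\chi]$ into the family of operators
\[
W^\theta_R[\chi]f(x,t)=\int e^{-i(x,t)^\T S^\theta w}\,\kappa_R(\phi(w,t))\,\chi(w)a(w,t)\,f(x-w)\,dw
\]
from $L^2(\R^d)$ to $L^2(\R^{d+1})$. By Plancherel's theorem, $L^2$ bounds on $G$ follow from bounds for these operators that are uniform in $\theta$.

\subsection{The oscillatory integral estimate}
Let $J$ be any skew-symmetric $d\times d$ matrix, let $\la\in\R^d$, and let $S=\binom{J}{\la^\T}$ have singular values $s_1\ge\dots\ge s_d$. Given $R$, put
\[
D=\prod_{i=1}^d(R+s_i),\qquad Z=1+R+s_1,
\]
\[
h(w)=\max\big\{|\bn(w)\cdot\xi|:\ \xi\in\R^{d+1},\ |\xi|\le1,\ |S^\T\xi|\le R\big\}.
\]
A smooth function $b$ supported in $K$ is \emph{$\ell$-regular} if $|\partial^\alpha b|\le C_\alpha\ell^{-|\alpha|}$ for all $\alpha$. The pair $(b,\ell)$ is \emph{admissible} if $R^{-1/2}\le\ell\le1$, the function $b$ is $\ell$-regular, and
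\[
\text{either}\quad\ell=R^{-1/2}\quad\text{or}\quad h\ge\ell\ \text{ on }\supp b.
\]
For a smooth $\zeta$ supported in $[\frac12,2]$, put $\kappa(s)=\int e^{i\sigma s}\zeta(\sigma/R)\,d\sigma$ and
\[
W_bf(x,t)=\int e^{-i(x,t)^\T Sw}\,\kappa(\phi(w,t))\,b(w,t)\,f(x-w)\,dw.
\]

\begin{prop}\label{prop:key}
There is $C_0=C_0(\Omega)\ge1$ with the following property. If $(b,\ell)$ is admissible, then
\begin{equation}\label{key1}
\|W_b\|^2\lc Z^\eps\frac{R}{D\ell^2}.
\end{equation}
If in addition $|\la\cdot w|\ge\gamma|\la|\ge C_0R$ on $\supp b$, then
\begin{equation}\label{key2}
\|W_b\|^2\lc Z^\eps\frac{R}{D\ell\gamma^2}.
\end{equation}
The implicit constants depend only on $\eps$, $\Omega$, $\zeta$ and the $C_\alpha$.
\end{prop}

The proposition applies to $W^\theta_R[\chi]$, with $S=S^\theta$ and $b=\chi a$. Indeed, for $R\ge2$ we split $\beta_R$ according to the sign of $\sigma$. Complex conjugation takes the negative part to the stated form, with $-S$ in place of $S$. For $R=1$ we choose $\zeta\ge0$ with so small a support that $\kappa$ has no zeros on $\phi(K)$, and absorb $\kappa_1(\phi)/\kappa(\phi)$ into the amplitude. From now on we omit $\theta$ from $J$, $\la$, $S$ and $s_i$.

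We record a lower bound for $h$. If $\vr(w_0)\le\frac12$, then $\bn(w)\cdot(w_0,1)\le\vr(w_0)-1\le-\frac12$. Testing with a multiple of $(w_0,1)$ gives
\begin{equation}\label{hlow}
h\gc\frac R{R+|S^\T(w_0,1)|};\qquad\text{in particular}\quad h\gc\frac R{R+|\la|}.
\end{equation}
So $(a,\ell)$ is admissible, for a small constant $c$, if
\begin{equation}\label{ell}
\ell=\max\Big(R^{-1/2},\ \frac{cR}{R+|S^\T(w_0,1)|}\Big).
\end{equation}

\begin{lem}\label{lem:cons}
There are constants $c_0>0$ and $C_1$ such that the following hold uniformly in $\theta$.
\begin{itemize}
\item[(i)] If $\chi a$ is $R^{-1/2}$-regular, then $\|W_R^\theta[\chi]\|^2\lc Z^{\eps-1}$.
\item[(ii)] $\|W_R^\theta[1]\|^2\lc R^{1-d+\eps}$.
\item[(iii)] Let $N\ge C_1R$, let $(\chi a,\ell)$ be admissible, and let $2\le k\le d$ and $B\ge1$ be real numbers. Suppose that
\[
\text{either}\quad|\la|\le c_0N\quad\text{or}\quad \frac R{D\ell}\lc B|\la|^{-k}.
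\]
Then $\|P_NW_R^\theta[\chi]\|^2\lc BN^{-k+\eps}$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is \eqref{key1} with $\ell=R^{-1/2}$, because $D\gc ZR^2$ for $d\ge3$.

For (ii) we may assume $Z\le R^{2d}$, by (i). Use \eqref{key1} and \eqref{ell} with $w_0=0$. By \eqref{s2} we have $D\gc(R+|\la|)^2R^{d-2}$, so $R/(D\ell^2)\lc R^{1-d}$.

For (iii) take $C_1=64C_0$. By (i) we may assume $Z\le N^{2d}$. Split the amplitude as $b'+b''$, where $b'=\beta(16\la\cdot w/N)\chi a$. On the support of $b'$, the $t$-derivative of the phase $-t\la\cdot w+\sigma\phi(w,t)$ is at most $N/4$ in modulus. The $t$-derivatives of $b'$ are bounded. Integration by parts in $t$ and Minkowski's inequality in $w$ show that $b'$ contributes $O(N^{-d})$. If $|\la|\le c_0N$ with $c_0$ small, then $b''=0$ and we are done.

Otherwise put $\gamma=N/(16|\la|)\lc1$. If $\gamma\ge\ell$, then $(b'',\ell)$ is admissible and \eqref{key2} applies to it. If $\gamma<\ell$, we apply \eqref{key1} to the unsplit amplitude and use $\ell^{-2}\lc\ell^{-1}\gamma^{-2}$. In both cases
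\[
\|P_NW_R^\theta[\chi]\|^2\lc N^{-d}+N^\eps B|\la|^{-k}\frac{|\la|^2}{N^2}\lc BN^{-k+\eps},
\]
since $k\ge2$ and $|\la|\gc N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local} in cases (I), (II) and (IV)}\label{sec:easy}
Interpolating Lemma \ref{lem:cons}(ii) with \eqref{L1} gives
\[
\sum_{R>N/C_1}\|P_N\cA_R\|_p\lc N^{-(d-1)/p'+\eps},\qquad1<p\le2.
\]
This is acceptable in all four cases, because $\frac{d-1}{p'}>\frac1p$ for $p>\frac d{d-1}$. There remain $O(\log N)$ values $R\le N/C_1$. For these we apply Lemma \ref{lem:cons}(iii) with $\chi=1$, $B=1$ and $\ell$ as in \eqref{ell}. We may assume $|\la|>c_0N$, so that $R\lc|\la|$.

In case (I) take $w_0=0$. Then $R/(D\ell)\lc|\la|/\cP_d\lc|\la|^{1-d}$.

In case (II) let the unit vector $e$ span $\ker J$, and write $\la=Jw_0+(\la\cdot e)e$ with $w_0\perp e$. Since $|w_0|\lc\|\La\|$, we have $\vr(w_0)\le\frac12$ for small $\La$. Also $S^\T(w_0,1)=(\la\cdot e)e$. The adjugate of $J^\T J$ is $ee^\T$ times the product of its nonzero eigenvalues, so
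\begin{equation}\label{det}
\cP_d=\det(J^\T J+\la\la^\T)^{1/2}\sim|\la\cdot e|\,|\theta|^{d-1}.
\end{equation}
Hence $D\gc\cP_d+R\cP_{d-1}\gc(R+|\la\cdot e|)|\theta|^{d-1}$, and again $R/(D\ell)\lc|\la|^{1-d}$.

In case (IV) take $w_0=0$. Then $\ell\gc\max(R^{-1/2},R/|\la|)\ge|\la|^{-1/3}$, while $R/D\le1/\cP_{d-1}\lc|\la|^{1-d}$. So $R/(D\ell)\lc|\la|^{4/3-d}$.

Thus $\|P_N\cA_R\|_2^2\lc N^{-k+\eps}$, with $k=d-1$ in cases (I) and (II), and $k=d-\frac43$ in case (IV). Interpolation with \eqref{L1} gives $\|P_N\cA_R\|_p\lc N^{-k/p'+\eps}$. Since $p_0=1+\frac1k$, we have $\frac k{p'}>\frac1p$ for $p>p_0$. \qed

\subsection{Proof of Theorem \ref{thm:local} in case (III)}
Here the $L^2$ bound has a loss where $h$ is small. We offset it by a gain in \eqref{L1}. By a \emph{sector} we mean either all of $\R^m$ or, when $m=2$, a plane sector of aperture less than $\pi$.

\begin{lem}\label{lem:cut}
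Let $m\le2$. For each $\nu\in\{1,\frac12,\frac14,\dots\}$ there are a partition of $\R^m$ into sectors $I$, and functions $\chi_{\nu,I}$ homogeneous of degree $0$, such that $\chi_{1,I}=1$, the functions $\chi_{\nu,I}a$ are $\nu$-regular, and:
\begin{itemize}
\item[(a)] $\sum_I\|\chi_{\nu,I}\|_{L^1(\mu)}\lc\nu^{1/(d-2)}$;
\item[(b)] for almost all $\theta\in I$ and all $R$, we have $h\gc\nu R/(R+s_d)$ on the support of $1-\chi_{\nu,I}$.
\end{itemize}
\end{lem}

\begin{proof}
The map $\nabla\vr$ is a diffeomorphism of $\Sigma$ onto the boundary $\Sigma^*$ of the polar body of $\Omega$, which is smooth and has positive curvature. Recall that a slab of width $\nu$ meets a closed, positively curved convex hypersurface of dimension $n$ in a set of measure $O(\nu^{\min(1,n/2)})$. We claim that, uniformly over two-dimensional subspaces $\Pi\subset\R^{d+1}$,
\begin{equation}\label{meas}
\mu\{\om:|\pr_\Pi\bn(\om)|\le\nu\}\lc\nu^{3/2},
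\end{equation}
where $\pr_\Pi$ is the orthogonal projection. Indeed, $\Pi$ has an orthonormal basis $(e,0)$, $(e',c')$. For $\om$ in this set, $y=\nabla\vr(\om)$ satisfies $|y\cdot e|\le\nu$ and $|y\cdot e'-c'|\le\nu$. If $\nu$ is small and the set is nonempty, then $|e'|\gc1$. The hyperplanes $\{y\cdot e=s\}$, $|s|\le\nu$, pass close to the origin. So they cut $\Sigma^*$ transversally, in convex hypersurfaces of dimension $d-2\ge1$ with curvatures comparable to $1$. In each of these the second condition defines a set of measure $O(\nu^{1/2})$. Integration in $s$ gives \eqref{meas}.

Let $\Pi(\theta)$ be a plane spanned by eigenvectors of $SS^\T$ for its two smallest eigenvalues, $0$ and $s_d^2$. Then $|S^\T\xi|\le s_d|\xi|$ on $\Pi(\theta)$, so
\begin{equation}\label{hPi}
h\ge\frac R{R+s_d}\,|\pr_{\Pi(\theta)}\bn|.
\end{equation}
If $m=1$, we take $\Pi(\theta)$ constant and use the single sector $\R$. If $m=2$, then $SS^\T$ is real analytic in the angle $\varphi$ of the unit vector $\theta$. By Rellich's theorem \cite[Ch.~II, \S6]{Ka} its eigenvalues and an orthonormal eigenbasis can be chosen analytic in $\varphi$. Two such eigenvalues either coincide or cross finitely often in $[0,2\pi]$. Hence we can split the circle into finitely many arcs of length at most $1$, on each of which $\Pi$ can be chosen Lipschitz in $\varphi$. Divide each of them into $1/\nu$ equal arcs. These define the sectors $I$.

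Let $\Pi_I$ be the plane of one direction inside $I$, and put
\[
\chi_{\nu,I}=\beta\big(|\pr_{\Pi_I}\bn|^2/(C_2\nu)^2\big).
\]
For large $C_2$ we have $\chi_{1,I}=1$, and $\chi_{\nu,I}=1$ wherever $|\pr_{\Pi(\theta)}\bn|\le\nu$ for some $\theta\in I$. So \eqref{hPi} gives (b). By \eqref{meas} the sum in (a) is $O(\nu^{5/2-m})$. This proves the lemma unless $(d,m)=(3,2)$.

Now let $(d,m)=(3,2)$. Then $J^\theta v=j(\theta)\times v$ with $j:\R^2\to\R^3$ linear and injective. Consider the quadratic form $E(\theta)=\la^\theta\cdot j(\theta)$. The computation \eqref{det} and \eqref{s2} show that $s_3(\theta)\sim|E(\theta)|$ for $|\theta|=1$.

Suppose that $E$ does not vanish identically. For $\nu<1$, replace $\chi_{\nu,I}$ by $0$ if $s_3(\theta)\ge\nu|\theta|$ throughout $I$. Then (b) persists, by \eqref{hlow} and $|\la|\lc s_3/\nu$. The set where $|E|\lc\nu$ meets the circle in $O(1)$ arcs of length $O(\nu^{1/2})$. So only $O(\nu^{-1/2})$ of the cutoffs remain, and the sum in (a) is $O(\nu)$.

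Suppose finally that $E=0$. The linear maps $\theta\mapsto\la^\theta$ with this property form a space of dimension $6-3=3$. It contains the three-dimensional space of maps $\theta\mapsto j(\theta)\times w_0$, $w_0\in\R^3$. So there is a fixed $w_0$ with $(S^\theta)^\T(w_0,1)=0$ for all $\theta$, and hence $h\gc|\bn\cdot(w_0,1)|$. We use the single sector $\R^2$ and the cutoff $\beta(\bn\cdot(w_0,1)/(C_2\nu))$. Then (b) holds, and (a) follows from the slab estimate on the surface $\Sigma^*$.
\end{proof}

As in \S\ref{sec:easy}, only $R\le N/C_1$ needs attention. Let $\Gamma_I$ be the Fourier multiplier operator in $u$ whose symbol is the indicator function of $I$. It is the identity or a product of two half-plane multipliers, so it is bounded on $L^{p_1}$, $1<p_1<\infty$, uniformly in $I$. Put
\[
\cA_R^\nu=\sum_I\cA_R[\chi_{\nu,I}]\,\Gamma_I,
\]
so that $\cA_R^1=\cA_R$. Let $\nu_0$ be the dyadic number in $[R^{-1/2},2R^{-1/2})$. Then $\cA_R$ is the sum of the $O(\log N)$ operators
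\[
\mathcal B=\cA_R^{2\nu}-\cA_R^\nu\quad(\nu_0\le\nu<1),\qquad\text{and}\qquad\mathcal B=\cA_R^{\nu}\quad(\nu=\nu_0).
\]
By \eqref{L1} and (a),
\begin{equation}\label{B1}
\|P_N\mathcal B\|_{p_1}\lc_{p_1}\nu^{1/(d-2)},\qquad1<p_1<\infty.
\end{equation}

At the frequency $\theta$, the operator $\mathcal B$ becomes $W_R^\theta[\chi]$. For the differences, $\chi=\chi_{2\nu,I'}-\chi_{\nu,I}$, where $I$ and $I'$ contain $\theta$. By (b), the pair $(\chi a,\ell)$ is admissible for
\[
\ell=\max\big(R^{-1/2},\ c\nu R/(R+s_d)\big)\le\nu.
\]
For the last operator, $\chi=\chi_{\nu_0,I}$ and we take $\ell=R^{-1/2}\sim\nu_0$. In both cases $(H_{d-1})$ gives
\[
\frac R{D\ell}\lc\frac{R+s_d}{\nu D}\le\frac1{\nu\,\cP_{d-1}}\lc\nu^{-1}|\la|^{1-d}.
\]
So Lemma \ref{lem:cons}(iii) yields
\begin{equation}\label{B2}
\|P_N\mathcal B\|_2\lc\nu^{-1/2}N^{-(d-1)/2+\eps}.
\end{equation}

Write $\frac1{p_0}=\frac{1-\vartheta}{p_1}+\frac\vartheta2$. As $p_1$ decreases to $1$, the number $\vartheta$ increases to $\frac2d$. Hence $\frac{1-\vartheta}{d-2}-\frac\vartheta2\ge0$, and interpolation of \eqref{B1} and \eqref{B2} gives
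\[
\|P_N\mathcal B\|_{p_0}\lc N^{-(d-1)/d+\eps}=N^{-1/p_0+\eps}.
\]
Since $\nu\gc N^{-1/2}$ and $d\ge3$, \eqref{B2} also gives $\|P_N\mathcal B\|_2\lc N^{-3/4+\eps}$. One more interpolation gives $\|P_N\mathcal B\|_p\lc N^{-1/p-\eta}$ for $p_0<p\le2$, with $\eta=\eta(p)>0$. We sum the $O(\log^2N)$ terms to finish the proof. \qed

\section{Proof of the oscillatory integral bound}\label{sec:osc}

We prove Proposition \ref{prop:key}. Put $L=Z^\eps$. It suffices to obtain the bounds with $L^C$ in place of $Z^\eps$, where $C$ depends only on $d$. We call a quantity \emph{negligible} if it is $O_M(Z^{-M})$ for every $M$. As $D\le Z^d$ and $\ell^{-1}\le Z$, negligible terms can be discarded. In \eqref{key2} we may assume $\gamma\lc1$, since otherwise $b=0$. Points of $\R^{d+1}$ are written $z=(w,t)$.

The function $q$ is $C^1$, and away from $0$ its Hessian is positive definite and homogeneous of degree $0$. Hence
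\begin{equation}\label{convex}
q(w')-q(w)-\nabla q(w)\cdot(w'-w)\sim|w'-w|^2,\qquad w,w'\in\R^d.
\end{equation}
In particular $1-\nabla\vr(\om)\cdot\om'\sim|\om-\om'|^2$ for $\om,\om'\in\Sigma$.

We use integration by parts in the following standard form. Let $g$ be supported in a ball of radius $O(\ell)$ in $\R^n$, with $|\partial^\alpha g|\lc\ell^{-|\alpha|}$. Suppose that $\Phi$ is real and that, on $\supp g$, we have $\ell|\nabla\Phi|\gc X$ and $\ell^{|\alpha|}|\partial^\alpha\Phi|\lc X$ for $|\alpha|\ge2$. Then
\begin{equation}\label{ibp}
\Big|\int e^{i\Phi}g\Big|\lc_M\ell^n(1+X)^{-M}.
\end{equation}

\subsection{Block decomposition at a fixed frequency}
We have
\[
W_b=\int\zeta(\sigma/R)\,U_\sigma[b]\,d\sigma,
\]
where, for $R/2\le\sigma\le2R$,
\[
U_\sigma[b]f(x,t)=\int e^{-i(x,t)^\T Sw+i\sigma\phi(w,t)}\,b(w,t)\,f(x-w)\,dw.
\]
The kernel of $U_\sigma[b]^*U_{\sigma'}[b']$ at $(y,y-v)$ is
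\begin{equation}\label{kernel}
e^{-iy^\T Jv}\iint e^{i\Phi}\,\overline{b(w,t)}\,b'(w+v,t)\,dw\,dt,
\end{equation}
where
\begin{equation}\label{phase}
\Phi=\sigma'Q+(\sigma'-\sigma)\phi(z)-z^\T Sv,\qquad Q=q(w+v)-q(w).
\end{equation}
On the support of the amplitude, $|v|\lc1$ and all derivatives of $Q$ in $w$ are $O(|v|)$.

Let $c_1>0$ be a small constant depending only on $\Omega$. By a partition of unity associated with a lattice of mesh $\sim c_1\ell$, write $b=\sum_jb_j$. There are $O(\ell^{-d-1})$ nonzero terms, and each is $\ell$-regular and supported in a ball of radius $c_1\ell$. Pick $z_j=(w_j,t_j)\in\supp b_j$. Fix $\sigma$, write $U_j=U_\sigma[b_j]$, and put
\[
F(z)=S^\T z-\sigma\nabla q(w).
\]

\begin{lem}\label{lem:block}
\textup{(i)} We have $\|U_j\|^2\lc L^d\ell/D$. Moreover $U_j^*U_k$ is negligible unless $|z_j-z_k|\lc L\ell$.

\textup{(ii)} The operator $U_jU_k^*$ is negligible unless
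\begin{equation}\label{interact}
|F(z)-F(z')|\le LR\ell\quad\text{for some }z\in\supp b_j,\ z'\in\supp b_k.
\end{equation}
\end{lem}

\begin{proof}
Take $\sigma'=\sigma$ in \eqref{phase}. Then $\nabla_z\Phi=\sigma\nabla_zQ-Sv$. Since $v^\T Jv=0$, \eqref{convex} gives $v\cdot\nabla_w\Phi\gc R|v|^2$. Also $|Sv|\le|\nabla_z\Phi|+O(R|v|)$. Therefore
\[
|\nabla_z\Phi|\gc R|v|+|Sv|,
\]
while the higher derivatives are $O(R|v|)$. By \eqref{ibp}, the kernel of $U_j^*U_k$ is negligible unless $\ell(R|v|+|Sv|)\le L$. This set of $v$ has measure $O(L^d\ell^{-d}D^{-1})$, and the kernel is always $O(\ell^{d+1})$. Schur's test gives the norm bound. On the same set $|v|\le L/(R\ell)\le L\ell$, which gives the second claim in (i).

The kernel of $U_jU_k^*$ at $((x,t),(x',t'))$ vanishes unless $|x-x'|\lc1$ and $t,t'\in[\frac12,4]$. It is an integral in $y$ with amplitude $b_j(x-y,t)\overline{b_k(x'-y,t')}$. The gradient of the phase is $F(x-y,t)-F(x'-y,t')$, and its higher derivatives are $O(R)$. If \eqref{interact} fails, then \eqref{ibp} applies with $X=LR\ell^2\ge L$.
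\end{proof}

If $R\le L$, the triangle inequality and Lemma \ref{lem:block}(i) give $\|W_b\|^2\lc L^C/D$, which implies the proposition. So assume $R>L$. Where $|\vr(w)-t|\ge c_1\ell$ on $K$, we have $|\kappa(\phi)|\lc R(R\ell)^{-M}\le R^{1-M/2}$, which is negligible. We may therefore keep only the blocks on whose support
\begin{equation}\label{near}
|\vr(w)-t|\lc c_1\ell.
\end{equation}

We sort these blocks into $O(\log Z)$ classes. For $\delta=\ell,2\ell,4\ell,\dots$, one class consists of the $j$ with $\delta\le h(w_j)<2\delta$. An \emph{exceptional} class consists of the $j$ with $h(w_j)<\ell$, and for it we set $\delta=\ell$. By admissibility it is empty unless $\ell=R^{-1/2}$. Fix a class, and let $b^\delta$ be the sum of its blocks. This function is $\ell$-regular. The Lipschitz constant of $h$ on $K$ depends only on $\Omega$. So, if $c_1$ is small, then on $\supp b^\delta$
\begin{equation}\label{hclass}
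h\lc\delta,\qquad\text{and}\quad h\ge\delta/2\ \text{ unless the class is exceptional}.
\end{equation}

\subsection{Summing the blocks}

\begin{lem}\label{lem:frozen}
We have $\|U_\sigma[b^\delta]\|^2\lc L^C/D$. Under the hypothesis of \eqref{key2},
\[
\|U_\sigma[b^\delta]\|^2\lc L^C\delta\gamma^{-2}/D.
\]
\end{lem}

\begin{proof}
Suppose that $|z-z'|\le\rho$ for all $z,z'\in\supp b^\delta$ satisfying the inequality in \eqref{interact}, where $\rho\ge\ell$. We first show that, for each $j$ in the class,
\begin{equation}\label{count}
\#\{k\text{ in the class}:\eqref{interact}\text{ holds}\}\lc L^{d+1}\rho/\ell.
\end{equation}
Cover $K$ by $O(1)$ balls of a small radius $c$, centered in $K$. It suffices to count the $k$ for which $z'$ lies in one such ball. Let $H$ be the Jacobian matrix of $F$ at its center. By skew-symmetry $|v\cdot H(v,0)|\gc R|v|^2$, so $|H^\T v|\gc R|v|$. Hence $\ker H$ is spanned by a unit vector $e$, and
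\[
|H\xi|\gc R\,|\xi-(\xi\cdot e)e|,\qquad\xi\in\R^{d+1}.
\]
The map $z\mapsto F(z)-Hz$ has Lipschitz constant $O(R)$ on $K$, and $O(cR)$ on our ball. Take two pairs $(z,z')$ and $(\tilde z,\tilde z')$ as in \eqref{interact}, with the same $j$ and with $z',\tilde z'$ in the ball. Put $\xi=z'-\tilde z'$ and $\xi_0=z-\tilde z$, so that $|\xi_0|\lc\ell$. Subtraction gives
\[
|H(\xi-\xi_0)|\lc LR\ell+cR|\xi|.
\]
For small $c$ it follows that $|\xi|\lc L\ell+|\xi\cdot e|$. So the points $z'$ with $z'\cdot e$ in a given interval of length $\ell$ lie in a ball of radius $O(L\ell)$. Since $z'\cdot e$ ranges over an interval of length $O(\rho)$, we obtain \eqref{count}.

The Cotlar--Stein lemma \cite[Ch.~VII]{St2} states that
\[
\Big\|\sum_jU_j\Big\|^2\le\Big(\sup_j\sum_k\|U_j^*U_k\|^{1/2}\Big)\Big(\sup_j\sum_k\|U_jU_k^*\|^{1/2}\Big).
\]
With Lemma \ref{lem:block} and \eqref{count} it gives $\|U_\sigma[b^\delta]\|^2\lc L^C\rho/D$. We can always take $\rho\sim1$, and this proves the first bound.

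For the second bound it suffices to show that we can take $\rho\sim L\ell+\delta\gamma^{-2}$. Let $z=(w,t)$ and $z'=(w',t')$ in $\supp b^\delta$ satisfy the inequality in \eqref{interact}. Put $\xi=z'-z=(v,s)$, and assume $|\xi|\ge L\ell$. Then
\begin{equation}\label{small}
|S^\T\xi|\le LR\ell+O(R|v|)\lc R|\xi|.
\end{equation}
By the definition of $h$ and \eqref{hclass}, both $\bn(w)\cdot\xi$ and $\bn(w')\cdot\xi$ are $O(\delta|\xi|)$. Let $\om=w/\vr(w)$ and $\om'=w'/\vr(w')$. The difference of these two quantities is
\begin{align*}
(\nabla\vr(w')-\nabla\vr(w))\cdot(w'-w)
&=\vr(w')\big(1-\nabla\vr(\om)\cdot\om'\big)+\vr(w)\big(1-\nabla\vr(\om')\cdot\om\big)\\
&\gc|\om-\om'|^2.
\end{align*}
Therefore
\begin{equation}\label{angle}
|\om-\om'|^2\lc\delta|\xi|.
\end{equation}

We claim that $|\om-\om'|+\ell\gc\gamma|\xi|$. Suppose instead that $|\om-\om'|+\ell\le c\gamma|\xi|$ with $c$ small. By \eqref{near},
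\[
v=s\om+O(|\om-\om'|+\ell)=s\om+O(c\gamma|\xi|).
\]
Hence $|s|\sim|\xi|$. As $|\la\cdot\om|\gc\gamma|\la|$, we also get $|\la\cdot v|\gc\gamma|\la||\xi|$. By skew-symmetry $s\,\la\cdot v=v\cdot S^\T\xi$, so \eqref{small} gives $\gamma|\la|\lc R$, with a constant depending only on $\Omega$. This contradicts $\gamma|\la|\ge C_0R$ if $C_0$ is large, and the claim follows.

The claim and \eqref{angle} give $\gamma|\xi|\lc(\delta|\xi|)^{1/2}+\ell$. Since $\ell\le\delta$ and $\gamma\lc1$, we conclude that $|\xi|\lc\delta\gamma^{-2}$.
\end{proof}

\subsection{Interaction of different frequencies}

\begin{lem}\label{lem:delta}
Up to a negligible term,
\[
\|W_{b^\delta}\|^2\lc\frac{LR}{\delta\ell}\,\sup_{R/2\le\sigma\le2R}\|U_\sigma[b^\delta]\|^2.
\]
\end{lem}

\begin{proof}
Write $W_{b^\delta}^*W_{b^\delta}=\int Y_\Delta\,d\Delta$, where
\[
Y_\Delta=\int\overline{\zeta(\sigma/R)}\,\zeta((\sigma+\Delta)/R)\,U_\sigma[b^\delta]^*\,U_{\sigma+\Delta}[b^\delta]\,d\sigma.
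\]
Clearly $\|Y_\Delta\|\lc R\sup_\sigma\|U_\sigma[b^\delta]\|^2$, and $Y_\Delta=0$ for $|\Delta|>2R$. For the exceptional class $R=(\delta\ell)^{-1}$, so we are done. For the other classes we show that $Y_\Delta$ is negligible when $\delta\ell|\Delta|\ge L$.

By \eqref{kernel}, the kernel of $Y_\Delta$ is, up to a unimodular factor, an integral in $(z,\sigma)$ with the phase \eqref{phase}, where $\sigma'=\sigma+\Delta$. We have
\[
\nabla_z\Phi=\sigma'\nabla_zQ+\Delta\nabla\phi(z)-Sv,\qquad\partial_\sigma\Phi=Q.
\]
Let $\xi$ attain the maximum in the definition of $h(w)$. Since $\nabla\phi(z)=\vr(w)\bn(w)+(0,\vr(w)-t)$, it follows from \eqref{near} and \eqref{hclass} that $|\xi\cdot\nabla\phi(z)|\gc\delta$, if $c_1$ is small. Also $|\xi\cdot Sv|\le R|v|$. Pairing $\nabla_z\Phi$ with $\xi$ gives
\begin{equation}\label{pair1}
\delta|\Delta|\lc|\nabla_z\Phi|+R|v|.
\end{equation}
Next we pair with $(v,0)$. The skew-symmetric term drops out, and
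\[
v\cdot\nabla_w\Phi=\sigma'\big(\nabla q(w+v)\cdot v-Q\big)+\sigma\big(Q-\nabla q(w)\cdot v\big)+\Delta Q.
\]
Both brackets are $\gc|v|^2$ by \eqref{convex}, and $\sigma,\sigma'\sim R$. Thus
\begin{equation}\label{pair2}
R|v|^2\lc|v|\,|\nabla_z\Phi|+|\Delta|\,|Q|.
\end{equation}

Put $V=R|v|+\delta|\Delta|$. We claim that
\begin{equation}\label{grad}
\ell|\nabla_z\Phi|+R|\partial_\sigma\Phi|\gc\ell V.
\end{equation}
This is clear unless $|\nabla_z\Phi|\le cV$ with $c$ small. In that case \eqref{pair1} gives $V\lc R|v|$. Then \eqref{pair2} gives
\[
R|v|^2\lc|\Delta|\,|Q|\lc\delta^{-1}R|v|\,|Q|.
\]
Hence $R|Q|\gc\delta R|v|\gc\ell V$, which proves \eqref{grad}.

The phase is linear in $\sigma$. For $|\alpha|\ge2$ and $|\alpha'|\ge1$,
\[
\ell^{|\alpha|}|\partial_z^\alpha\Phi|\lc\ell^2(R|v|+|\Delta|)\lc\ell V,
\qquad
R\ell^{|\alpha'|}|\partial_\sigma\partial_z^{\alpha'}\Phi|\lc\ell R|v|\le\ell V.
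\]
Rescale $\sigma$ so that it ranges over an interval of length $\sim\ell$, and apply \eqref{ibp} on each block with $X=\ell V\ge\ell\delta|\Delta|\ge L$. The kernel of $Y_\Delta$ is then negligible. It is supported where $|v|\lc1$, so Schur's test finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Lemmas \ref{lem:frozen} and \ref{lem:delta} give
\[
\|W_{b^\delta}\|^2\lc L^C\frac R{D\delta\ell}\le L^C\frac R{D\ell^2}.
\]
Under the hypothesis of \eqref{key2} they give $\|W_{b^\delta}\|^2\lc L^CR/(D\ell\gamma^2)$. We sum over the $O(\log Z)$ classes.
\end{proof}

\section{Sharpness and examples}\label{sec:nec}

\subsection{Necessity of $p>\frac d{d-1}$}
Stein's example \cite{St1} works for every tilt. Let
\[
f(x,u)=|x|^{1-d}\big(\log(1/|x|)\big)^{-1}\quad\text{for }|x|<\tfrac12,\ |u|<C,
\]
with $C$ large, and let $f=0$ elsewhere. Then $f\in L^p(G)$ for $p\le\frac d{d-1}$. If $1\le\vr(x)\le2$, $|u|\le1$ and $t=\vr(x)$, then $x\in t\Sigma$ and $A_tf(x,u)=\infty$. Approximating $f$ from below by test functions shows that $\fM$ is unbounded for these $p$. This completes the proofs of Theorems \ref{thm:metivier} and \ref{thm:m2}.

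\subsection{End of the proof of Theorem \ref{thm:stable}}
It remains to show that (i) implies (ii). Suppose that $\rank J^\theta\le d-2$ for some unit vector $\theta$. Choose $\la\ne0$ in the range of $J^\theta$, or arbitrarily if $J^\theta=0$, and put $\La=s\,\theta\la^\T$ with $s>0$. Then $\la^\theta=s\la\ne0$ and $\rank S^\theta\le d-2$, so $r\le d-2$. By Theorem \ref{thm:known}(i), $\fM$ is unbounded on $L^p(G)$ for $p\le\frac{d-1}{d-2}$, however small $s$ is. So (i) fails. \qed

\subsection{Examples}
On the quaternionic Heisenberg group, where $d=4$ and $m=3$, the range is $p>\frac43$ for every tilt. The product $\mathbb H^n\times\R$, with the last factor horizontal, has $d=2n+1$ and $m=1$. It is not a M\'etivier group, yet the range is $p>\frac d{d-1}$ for every tilt. For the free two-step group on $d\ge3$ generators, $J^\theta$ runs over all skew-symmetric matrices. This group is therefore stable under small tilts if and only if $d=3$.

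\appendix

\section{From a single scale to the global maximal operator}\label{app}

We show that Theorem \ref{thm:local} implies the $L^p$ boundedness of $\fM$ for $p_0<p<2$. Larger $p$ follow by interpolation with $L^\infty$. We use the bootstrapping method of Nagel, Stein and Wainger \cite{NSW}, in the form given in \cite{Ca}.

As the $J_i$ are linearly independent, $G$ is stratified. Let $\cL$ be its left-invariant sub-Laplacian, and put
\[
\Phi_n=\beta(4^{-n}\cL),\qquad Q_n=\Phi_n-\Phi_{n-1},\qquad\widetilde Q_n=\widetilde\beta(4^{-n}\cL),
\]
where $\widetilde\beta\in C_c^\infty((0,\infty))$ equals $1$ on $[\frac14,2]$. Then $\widetilde Q_nQ_n=Q_n$. We use two known facts. First, for $g\in C_c^\infty(\R)$ the operator $g(\cL)$ is right convolution with a Schwartz function \cite{Hu}. So $\Phi_n$ and $\widetilde Q_n$ are dominated by the Hardy--Littlewood maximal operator $\mathcal M$ of $G$, which is bounded on $L^p$ for $p>1$ \cite{FS}. Second, the multiplier theorem for $\cL$ \cite{Ch} implies
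\begin{equation}\label{LP}
\Big\|\Big(\sum_n|Q_nf|^2\Big)^{1/2}\Big\|_{L^p}\lc\|f\|_{L^p},\qquad1<p<\infty.
\end{equation}

We claim that there is $c>0$ such that, for $j\ge1$,
\begin{equation}\label{gain}
\Big\|\sup_{1\le t\le2}|A_t\widetilde Q_jf|\Big\|_{L^p}\lc2^{-cj}\|f\|_{L^p}.
\end{equation}
Let $Y=2^{\lfloor j/2\rfloor}$, let $\Gamma$ be the multiplier operator in $u$ with symbol $\beta(|\theta|/Y)$, and put $\cA'=\sum_{R\le Y}\cA_R\Gamma$. By Lemma \ref{lem:cons}(i) and \eqref{s2}, $\|\cA-\cA'\|_2\lc Y^{-1/4}$. For fixed $t$, the operator $\cA'$ is right convolution with
\[
k_t(w,v)=a(w,t)\,Y\check\beta(Y\phi(w,t))\,Y^mg(Y(v-t\La w)),
\]
where $g$ is a fixed Schwartz function. If $\cL'$ is the right-invariant sub-Laplacian, then $(\cL f)*k_t=f*\cL'k_t$ and $\|\cL'k_t\|_{L^1}\lc Y^2$. Since $\widetilde Q_j$ is $4^{-j}\cL$ times an operator that is uniformly bounded on $L^2$, we get $\|\cA'\widetilde Q_j\|_2\lc4^{-j}Y^2$. Hence $\|\cA\widetilde Q_j\|_2\lc2^{-j/8}$. Interpolation with the trivial $L^1$ bound gives $\|\cA\widetilde Q_j\|_p\lc2^{-c'j}$ with $c'>0$. By Bernstein's inequality in $t$ and Theorem \ref{thm:local}, the left side of \eqref{gain} is at most a constant times
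\[
\sum_NN^{1/p}\min\big(N^{-1/p-\eta},\,2^{-c'j}\big)\|f\|_{L^p}\lc2^{-cj}\|f\|_{L^p}.
\]

Now let $E\subset(0,\infty)$ be finite, and let $B<\infty$ be the $L^p$ norm of the operator $f\mapsto\max_{t\in E}|A_tf|$. It suffices to bound $B$ independently of $E$. Put $E_n=E\cap[2^{-n},2^{1-n})$. For $t\in E_n$ we write
\[
A_tf=A_t\Phi_nf+\sum_{j\ge1}A_t\widetilde Q_{n+j}Q_{n+j}f.
\]
The first term is $O(\mathcal Mf)$. For each $j$ consider the linear map
\[
(g_n)_n\mapsto\big((A_t\widetilde Q_{n+j}g_n)_{t\in E_n}\big)_n,
\]
with the maximum norm in $t$. By \eqref{gain} and dilation invariance, it maps $L^p(\ell^p)$ to $L^p(\ell^p(\ell^\infty))$ with norm $O(2^{-cj})$. By positivity, $|A_t\widetilde Q_{n+j}g_n|\lc A_t\mathcal M(\sup_n|g_n|)$. So it maps $L^p(\ell^\infty)$ to $L^p(\ell^\infty(\ell^\infty))$ with norm $O(B)$. By interpolation it maps $L^p(\ell^2)$ to $L^p(\ell^2(\ell^\infty))$ with norm $O(2^{-cjp/2}B^{1-p/2})$. We apply this to $g_n=Q_{n+j}f$, use \eqref{LP} and sum in $j$. The result is $B\lc1+B^{1-p/2}$, and so $B\lc1$. \qed

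\begin{thebibliography}{99}

\bibitem{ACPS} T. C. Anderson, L. Cladek, M. Pramanik and A. Seeger, \emph{Spherical means on the Heisenberg group: stability of a maximal function estimate}, J. Anal. Math. 145 (2021), 1--28.

\bibitem{Ca} A. Carbery, \emph{Differentiation in lacunary directions and an extension of the Marcinkiewicz multiplier theorem}, Ann. Inst. Fourier 38 (1988), 157--168.

\bibitem{Ch} M. Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. 328 (1991), 73--81.

\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

\bibitem{Hu} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984), 253--266.

\bibitem{Ka} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{LY} N. Liu and L. Yan, \emph{Singular spherical maximal operators on a class of degenerate two-step nilpotent Lie groups}, arXiv:2207.12725.

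\bibitem{MS} D. M\"uller and A. Seeger, \emph{Singular spherical maximal operators on a class of two step nilpotent Lie groups}, Israel J. Math. 141 (2004), 315--340.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. 75 (1978), 1060--1062.

\bibitem{NaT} E. K. Narayanan and S. Thangavelu, \emph{An optimal theorem for the spherical maximal operator on the Heisenberg group}, Israel J. Math. 144 (2004), 211--219.

\bibitem{NeT} A. Nevo and S. Thangavelu, \emph{Pointwise ergodic theorems for radial averages on the Heisenberg group}, Adv. Math. 127 (1997), 307--334.

\bibitem{RSS} J. Roos, A. Seeger and R. Srivastava, \emph{Lebesgue space estimates for spherical maximal functions on Heisenberg groups}, Int. Math. Res. Not. IMRN (2022); arXiv:2103.09734.

\bibitem{Ry} J. Ryu, \emph{Perturbed Nevo--Thangavelu maximal functions on two-step nilpotent groups}, arXiv:2611.28400.

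\bibitem{RS1} J. Ryu and A. Seeger, \emph{Spherical maximal functions on two step nilpotent Lie groups}, Adv. Math. 453 (2024); arXiv:2309.07725.

\bibitem{RS2} J. Ryu and A. Seeger, \emph{Failure of stability of a maximal operator bound for perturbed Nevo--Thangavelu means}, arXiv:2510.14180.

\bibitem{St1} E. M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976), 2174--2175.

\bibitem{St2} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
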